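\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\thispagestyle{empty}

\begin{center}
{\LARGE An essential singularity for the vertex-reinforced\\[1mm]
jump process on hyperbolic lattices}\\[3mm]
{\small Claude. Autonomous unpublished manuscript}
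\end{center}

\begin{abstract}
We prove that the vertex-reinforced jump process and the supersymmetric sigma
model $H^{2|2}$ have a phase transition of infinite order on every Cayley graph
of a non-elementary hyperbolic group, and on every regular tiling of the
hyperbolic plane. At weight $W_c+\eps$, the escape probability and the half
moment of the limit of the Sabot--Zeng martingale are at most
$\exp(-\eps^{-c})$, and the expected time spent at the starting point is at least
$\exp(\eps^{-c})$. At $W_c$, the half moment of the martingale in a ball of radius $R$ is at most
$\exp(-R^{1/3-o(1)})$. Singularities of this kind were known for trees.
The proof needs no information on the location of $W_c$.\\[1mm]
{\footnotesize Key words: nonlinear sigma model, vertex-reinforced jump process,
critical behavior, hyperbolic group.}
\end{abstract}

\section{Introduction}
In \cite{ST15}, Sabot and Tarr\`es identified the random environment of the
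vertex-reinforced jump process (VRJP) with a marginal of $H^{2|2}$, Zirnbauer's
model for the Anderson transition \cite{Zir91,DSZ10}. On an infinite graph, the
phase can be read off from a positive martingale found by Sabot and Zeng
\cite{SZ19}: the process is transient precisely when its limit is positive.
Disertori, Merkl, and Rolles \cite{DMR17} traced this martingale, and an infinite
family of others, back to the symmetries of $H^{2|2}$. By Poudevigne's
monotonicity theorem \cite{Pou24}, the two phases are separated by a single
critical weight $W_c$. We ask how the limit of the martingale disappears as the
weight decreases to $W_c$.

For the Bethe lattice, Efetov \cite{Efe87} and Zirnbauer \cite{Zir86} predicted
that the Anderson transition is governed by an essential singularity
$\exp(\pm c/\sqrt\eps)$ instead of a power law. Poudevigne and Wildemann
\cite{PW24} proved this for the VRJP and $H^{2|2}$ on regular trees, and Rapenne
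\cite{Rap23} showed that the critical martingale on a tree decays like
$\exp(-cR^{1/3})$. On a tree the environment is a branching random walk, and
$W_c$ is explicit \cite{BS12}. Both proofs rest on this structure.

It is then natural to ask whether the singularity is caused by the absence of
loops. Hyperbolic lattices are the standard test case, since they grow
exponentially but may have loops of all lengths. Localization on them has been
studied in \cite{CMB24,AMS26,BO26}. The numerical evidence on its critical
behavior is inconclusive: a power law is fitted in \cite{LPWH23}, whereas
\cite{SLR26} finds the data also compatible with an essential singularity.

For $H^{2|2}$, we show that the transition has an essential singularity on every
hyperbolic lattice; see Theorems \ref{th:main} and \ref{th:window}. This is in
contrast to percolation, which has power laws on these graphs by a theorem of
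Hutchcroft \cite{Hut19}. Our bounds are one-sided. We recover the exponent $1/3$
of the tree at $W_c$, but we do not obtain the exponent $1/2$ above $W_c$.

The mechanism is the following. At $W_c$ the half moments of the field, summed
over a ball, grow only polynomially. Most of this sum comes from fields which
make large excursions on their way to the boundary, and such fields turn out to
contribute little to the martingale. The other fields are confined to a strip,
which is expensive. For branching random walks this is the argument of
\cite{PW24,Rap23}. Here the increments of the field are dependent, and we have
no analog of the BK inequality used in percolation. Several known ideas enter
in their place. The random barriers are adapted from Gou\"ezel's proof of
Ancona's inequalities \cite{Gou14}, the use of empty half-spaces is inspired by
\cite{Hut19}, the branching criterion is a form of the one of Lyons and Pemantle
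\cite{LP92}, and the deformation of the field is of the Mermin--Wagner type used
in two dimensions in \cite{MR09,Sab21,KP21}.

\paragraph{Overview of this article.}
Section \ref{se:results} contains the definitions and the results, and Section
\ref{se:tools} the probabilistic and geometric tools. In Section
\ref{se:apriori} we bound a restricted two-point function at $W_c$ by embedding
a branching structure into the lattice. From this we deduce in Section
\ref{se:barriers} that walks avoiding a ball around a point of a geodesic have
doubly exponentially small weight. In Section \ref{se:window} we bound the
susceptibility in a window of polynomial width above $W_c$. Section
\ref{se:confinement} estimates the cost of confining the field. The main
results are proved in Section \ref{se:proofs}.

\section{Definitions and main results}\label{se:results}

\subsection{Finite graph}
Consider a finite connected graph with vertex set $V$ and weights
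$W_{ij}=W_{ji}>0$ on its edges. Put $W_{ij}=0$ for $i\not\sim j$. The
horospherical field $u$ of $H^{2|2}$, pinned by $u_a=0$ at a vertex $a$, has the law
\begin{align}\label{eq:mu}
\mu_a^W(du)=\prod_{(i\sim j)}e^{-W_{ij}[\cosh(u_i-u_j)-1]}\sqrt{D_W(u)}
\prod_{i\ne a}e^{-u_i}\frac{du_i}{\sqrt{2\pi}} .
\end{align}
Here $D_W(u)$ is the sum over spanning trees of the product of
$W_{ij}e^{u_i+u_j}$ over the edges of the tree. Our two-point function is
\begin{align}
\tau(a,b)=\E_{\mu_a^W}\big[e^{u_b/2}\big].
\end{align}
In a disconnected graph it is computed in the component of $a$, and is zero if
$b$ lies in another component. For disjoint sets $A,A'$ we write $\tau(A,A')$ for
the two-point function of the graph in which each of them is collapsed to one
vertex, parallel weights being added. A subscript, as in $\tau_D$, indicates a
subgraph, or the subgraph induced by a set $D$.

\subsection{Infinite graph}
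A \emph{hyperbolic lattice} is a connected locally finite graph $\G$ on which a
non-elementary word hyperbolic group $\Gamma$ acts by automorphisms,
transitively on the vertices and with finite stabilizers. Examples are all
Cayley graphs of such groups and all regular tilings of hyperbolic space by
compact cells. We fix $\G$ and a vertex $o$, and give every edge the weight $W$.
The VRJP starts at $o$ and jumps to a neighbor $j$ at rate $W(1+L_j)$, where $L_j$
is the time spent at $j$ so far.

Let $d$ be the graph distance, $B(x,r)$ the closed ball, and $\Lambda_R=B(o,R)$.
Collapse the complement of $\Lambda_R$ to a vertex $\delta_R$, pin the field
there, and put $\psi^{(R)}=e^{u_o}$. By \cite{SZ19,DMR17}, these variables can be
coupled so that they form a martingale. Denote its limit by $\psi^{(\infty)}$ and set
\begin{align}
F_R(W)=\E\sqrt{\psi^{(R)}}=\tau(o,\delta_R),\qquad
\theta(W)=\E\sqrt{\psi^{(\infty)}} .
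\end{align}
Then $F_R(W)\downarrow\theta(W)$ as $R\to\infty$. The VRJP is transient if
$\theta(W)>0$ and recurrent otherwise \cite{SZ19}. The function $\theta$ is
non-decreasing \cite{Pou24}, and $W_c=\inf\{W:\theta(W)>0\}$ belongs to
$(0,\infty)$, because $\G$ has bounded degree and is non-amenable \cite{ST15,ACK14}.

\begin{theorem}[Essential singularity]\label{th:main}
On every hyperbolic lattice, $\theta(W_c)=0$, and there is $c>0$ such that for
all sufficiently small $\eps>0$
\begin{align}
0<\theta(W_c+\eps)\le\exp(-\eps^{-c}).
\end{align}
\end{theorem}

This is a consequence of the following finite volume estimate.

\begin{theorem}[Critical window]\label{th:window}
There is $A<\infty$ such that for all sufficiently large $R$ and all
$W\le W_c+R^{-A}$,
\begin{align}
\sum_{y\in\Lambda_R}\tau_{\Lambda_R}(o,y)\le R^A
\qquad\text{and}\qquad
F_R(W)\le\exp\Big(-\frac{R^{1/3}}{(\log R)^A}\Big).
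\end{align}
\end{theorem}

The exponent $1/3$ is optimal on trees, by \cite{Rap23}. The second quantity
in the next corollary is the one studied in \cite{PW24}.

\begin{corollary}[Escape probability and local time]\label{co:walk}
There is $c>0$ such that the following holds at $W=W_c+\eps$ for all
sufficiently small $\eps>0$. The probability that the VRJP never returns to $o$
is at most $\exp(-\eps^{-c})$. The expected total time which it spends at $o$ is
at least $\exp(\eps^{-c})$.
\end{corollary}

The three statements are proved in Section \ref{se:proofs}. By monotonicity we
may assume $W\in[W_c/2,2W_c]$. The constants $c,C>0$ depend only on $\G$ and may
change from line to line.

\section{Some tools}\label{se:tools}

\subsection{The random potential}
For a finite weighted graph and $\eta\in[0,\infty)^V$, let $\nu^{W,\eta}$ be the
law of the random vector $\beta$ with
\begin{align}\label{eq:laplace}
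\E\big[e^{-\langle\lambda,\beta\rangle}\big]=
\prod_{(i\sim j)}e^{W_{ij}(1-\sqrt{1+\lambda_i}\sqrt{1+\lambda_j})}
\prod_{i\in V}\frac{e^{\eta_i(1-\sqrt{1+\lambda_i})}}{\sqrt{1+\lambda_i}},
\qquad\lambda\in(-1,\infty)^V;
\end{align}
see \cite{STZ17,SZ19,DMR17}. Unless stated otherwise, $\eta=0$. The matrix
$H_\beta=(2\beta_i\delta_{ij}-W_{ij})$ is positive definite. Its inverse
$G(a,b)$ is the sum, over the walks from $a$ to $b$, of the product of the weights
of the steps times a factor $1/(2\beta_i)$ for each visit to a vertex $i$.
We use two restricted sums of the same kind.
\begin{itemize}
\item For $v\in S$ and $A\cap S=\emptyset$, the sum $\varphi^S(v,A)$ runs over the walks from
$v$ which stay in $S$ until their last step and end in $A$. The factor of the last vertex
is omitted.
\item For distinct $z,z'\notin S$, the sum $w^S(z,z')$ runs over the walks from
$z$ to $z'$ whose inner vertices are in $S$. The factors of both ends are omitted.
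\end{itemize}
Both are decreasing functions of $\beta_S$. We need the following facts.
The first one is read off from \eqref{eq:laplace}, the second one is from
\cite{STZ17}, and the third one follows from \cite[Lemma 5]{SZ19}.

\begin{itemize}
\item[(P1)] The restrictions of $\beta$ to disjoint non-adjacent sets are
independent. The law of $\beta_S$ is $\nu^{W|_S,\eta^S}$ with
$\eta_i^S=\eta_i+\sum_{j\notin S}W_{ij}$. Increasing $\eta$ by $h\ge0$ amounts to adding
independent variables $\zeta_i\ge0$ with
$\E e^{-\lambda\zeta_i}=e^{h_i(1-\sqrt{1+\lambda})}$.
\item[(P2)] Put $\psi^a_b=G(a,b)/G(a,a)$, which equals
$\varphi^{V\setminus\{a\}}(b,a)$ for $b\ne a$. On a connected graph,
$\log\psi^a$ has the law $\mu_a^W$ and is independent of $G(a,a)$. The variable
$1/(2G(a,a))$ is Gamma distributed with shape $1/2$ and rate $1$.
\item[(P3)] Let $a\in T\subset V$. Given $\beta_{V\setminus T}$, the restriction of
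$\log\psi^a$ to $T$ has the law \eqref{eq:mu} with the weights
$w^{V\setminus T}(z,z')$. In particular, for $T=\{a,b\}$ and
$w=w^{V\setminus T}(a,b)$, the variable $\psi_b^a$ has the inverse Gaussian
density $\sqrt{w/2\pi}\,t^{-3/2}e^{-w(t-1)^2/2t}$, whose mean is $1$.
\end{itemize}
Since $H_\beta\psi^a\ge0$, with equality away from $a$, we have
\begin{align}\label{eq:harnack}
W_{ij}\psi^a_j\le2\beta_i\psi^a_i\qquad\text{for all }i\sim j.
\end{align}
On subgraphs of $\G$, taking $\lambda=-\frac12\mathbf 1_S$ in \eqref{eq:laplace} gives
\begin{align}\label{eq:expmoment}
\E\exp\Big(\frac12\sum_{i\in S}\beta_i\Big)\le C^{|S|}.
\end{align}

\subsection{The two-point function}
The half moment of the inverse Gaussian law in (P3) is
\[
\Phi(w)=\frac1{\sqrt\pi}\int_0^\infty\sqrt{\frac{2w}{2w+s}}\;\frac{e^{-s}}{\sqrt s}\,ds .
\]
This function is increasing and concave, and $\Phi(w)\le\min(1,Cw^{1/4})$. Hence
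it is subadditive, and $\Phi(tw)\le t\Phi(w)$ for $t\ge1$.

\begin{lemma}[Basic properties]\label{le:basic}
\mbox{}
\begin{itemize}
\item[(a)] $\tau(a,b)=\E\,\Phi(w^{V\setminus\{a,b\}}(a,b))$ for $a\ne b$. On a connected graph,
$\tau(a,b)=\E\sqrt{\psi^x_a\psi^x_b}$ for every vertex $x$.
\item[(b)] If every path from $a$ to $b$ visits $x$, then
$\tau(a,b)=\tau(a,x)\tau(x,b)$, and each factor may be computed in the part of
the graph on its own side of $x$.
\item[(c)] $\tau(a,b)$ does not decrease when a weight is increased, an edge is added,
or two vertices are identified (Poudevigne \cite{Pou24}).
\item[(d)] Let $S,A,A'$ be disjoint, $v\in S$, and $z,z'\notin S$. Then
\begin{gather*}
\E\sqrt{\varphi^S(v,A)}\le\tau_{S\cup A}(v,A),\qquad
\E\,\Phi(w^S(z,z'))\le\tau_{S\cup\{z,z'\}}(z,z'),\\
\tau_{A\cup S\cup A'}(A,A')\le\sum_{z\in A,\,z'\in A'}\tau_{S\cup\{z,z'\}}(z,z').
\end{gather*}
\item[(e)] If $W_{bb'}\ge W_c/2$, then $\tau(a,b)\le C\tau(a,b')$.
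\end{itemize}
\end{lemma}
\begin{proof}
The first formula in (a) is (P3). By \eqref{eq:mu}, moving the pinning from $a$
to $x$ multiplies the law of the field, taken modulo constants, by
$e^{u_x-u_a}$. So the expectation of a function of $\psi^x$ which is homogeneous
of degree one does not depend on $x$. This gives the second formula. Part (b)
follows from it and (P1).

For (c), let $i,j$ be the two vertices concerned. If they lie in different
components, use (b). Otherwise take $x=i$ and condition on
$\beta_{V\setminus\{i,j\}}$, whose law is not affected by the operation. Then
$t=\psi^i_j$ is inverse Gaussian with a parameter $w$, where $w-W_{ij}\ge 0$ does not
depend on $W_{ij}$, and
\begin{align}\label{eq:F}
\sqrt{\psi^i_a\psi^i_b}=F(t):=\sqrt{(p+qt)(p'+q't)}
\end{align}
with non-negative coefficients determined by the conditioning. The function $F$ is concave, and the law of $t$
decreases in the convex order as $w$ grows. So $\E F(t)$ increases with $w$. Its
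limit $F(1)$ is the value in the graph in which $i$ and $j$ are identified.

Deleting vertices outside $S$ decreases $\beta_S$ in the coupling of (P1). This
gives the first two bounds in (d). The third one follows from (a) and the
subadditivity of $\Phi$. For (e), take $(i,j)=(b,b')$. The conditional
expectations of $\sqrt{p+qt}$ and $\sqrt{t(p+qt)}$ are both comparable to
$\sqrt{p+q}$, uniformly in $w\ge W_c/2$.
\end{proof}

The next lemma bounds the derivative in terms of an electrical quantity.
For an edge $e=\{i,j\}$ of a connected graph, let $f_e$ be the function with
$f_e(i)=0$ and $f_e(j)=1$ which is harmonic elsewhere for the conductances
$W_{vv'}\psi^x_v\psi^x_{v'}$. Put $\Delta_e=f_e(a)-f_e(b)$.

\begin{lemma}[Derivative]\label{le:derivative}
If $W_e\ge W_c/2$, then for every vertex $x$
\begin{align}
\frac{\partial\tau(a,b)}{\partial W_e}
\le C\,\E\Big[\sqrt{\psi^x_a\psi^x_b}\;\Delta_e^2\Big]
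\le C\big(\tau(a,i)+\tau(a,j)\big).
\end{align}
\end{lemma}
\begin{proof}
By homogeneity, the middle term does not depend on $x$. Take $x=i$ and condition as in
\eqref{eq:F}. Then $f_e(a)=qt/(p+qt)$ and $f_e(b)=q't/(p'+q't)$, so that
\[
|F''(t)|=\frac{(pq'-p'q)^2}{4F(t)^3}=\frac{F(t)\Delta_e^2}{4t^2}.
\]
Since $F(t)/F(1)$ lies between $1$ and $t$, we get
$|F(t)-F(1)-F'(1)(t-1)|\le|F''(1)|(t+1/t)^5$. The affine part has an expectation
independent of $w$. The logarithmic derivative in $w$ of the density of $t$ is
$1/(2w)-(t-1)^2/(2t)$, and all moments of $t+1/t$ are bounded for $w\ge W_c/2$.
Hence $\partial_w\E F(t)\le C|F''(1)|\le C\,\E[t^2|F''(t)|]$, which is the first inequality.

The second one is trivial if $a=b$ or if $a$ or $b$ lies on $e$. Otherwise take
$x=b$ and $S=V\setminus\{b,i,j\}$. Then $|\Delta_e|$ is at most the probability
that the Markov chain of the conductances, started at $a$, visits $e$ before $b$. This probability is
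$\sum_{v\in e}\varphi^S(a,v)\psi^b_v/\psi^b_a$. As
$\Delta_e^2\le|\Delta_e|^{1/2}$, the middle expectation is at most
$\sum_{v\in e}\E\sqrt{\varphi^S(a,v)\psi^b_v}$. By (P3), the conditional
expectation of $\sqrt{\psi^b_v}$ given $\beta_{V\setminus\{b,v\}}$ is at most $1$.
Lemma \ref{le:basic}(c,d) concludes the proof.
\end{proof}

\subsection{Hyperbolic geometry}
We refer to \cite{GH90} for background. The Gromov product
$(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$ is $1$-Lipschitz in each argument, and
$(y|z)_x+(y|x)_z=d(x,z)$. As $\G$ is quasi-isometric to $\Gamma$, there is $d_0\ge1$ with
\begin{align}\label{eq:hyp}
(y|z)_x\ge\min\{(y|v)_x,(v|z)_x\}-d_0\qquad\text{for all }x,y,z,v.
\end{align}
We use the following standard facts.
\begin{itemize}
\item[(G1)] The distance from $x$ to any geodesic $[y,z]$ is at most $(y|z)_x+C$.
\item[(G2)] The intrinsic distance $d_\Lambda$ of a ball $\Lambda$ satisfies
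$d_\Lambda\le d+C$. Any three points of $\Lambda$ have a \emph{center}
$x\in\Lambda$, at which their three Gromov products are at most a constant $C_1$.
\item[(G3)] There is $C_0\ge1$ such that for all vertices $x,z,z_1,z_2$, some
$\gamma\in\Gamma$ satisfies $d(z,\gamma z_1)\le C_0$ and $(x|\gamma z_2)_z\le C_0$.
\item[(G4)] Fix $\kappa\in(0,1]$ with $e^{\kappa d_0}\le5/4$. For each $x$ there is a
metric $\rho_x$ on the vertices with
$\frac12e^{-\kappa(y|z)_x}\le\rho_x(y,z)\le e^{-\kappa(y|z)_x}$ for $y\ne z$.
\end{itemize}
Fact (G3) follows from the stability of quasi-geodesics and \cite[Lemma 2.4]{Gou14},
which states that for $g,g'\in\Gamma$ there is $a$ of bounded word length with
$|gag'|\ge|g|+|g'|$. Fact (G4) is the chain construction of
\cite[Chapter 7]{GH90}, which uses only \eqref{eq:hyp}. We fix
\[
M=2(C_0+d_0)+1/\kappa,\qquad L=M+4C_0+2d_0,\qquad M_0=C_0+C_1+2d_0+1.
\]
Applying (G3) with $d(z_1,z_2)=\lceil L\rceil+\lceil C_0\rceil$, we see that
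\begin{align}\label{eq:extend}
\text{for all $x,z$ there is $p$ with }L\le d(z,p)\le2L\text{ and }(x|p)_z\le C_0 .
\end{align}

\section{An a priori bound at the critical point}\label{se:apriori}

Call $z$ \emph{exposed} in a finite set $D\ni z$ if there is a vertex $p$ with
$L\le d(z,p)\le2L$ and $(y|p)_z\le M$ for all $y\in D$. Thus $D$ leaves a
cone next to $z$ empty. Let $\tau^*(a,b)$ be the supremum of $\tau_D(a,b)$ over
the finite sets $D$ in which both $a$ and $b$ are exposed.

\begin{proposition}[Exposed two-point function]\label{pr:apriori}
For all $W\le W_c$ and $n\ge0$, one has $\sum_{b:\,d(o,b)=n}\tau^*(o,b)\le C$.
\end{proposition}

We first give a criterion for transience.

\begin{lemma}[Branching criterion]\label{le:branching}
Let $\K$ be a finite connected graph with a root $a$ and some marked vertices
$y\ne a$. Let $\T$ be obtained by gluing a copy of $\K$, by its root, to each
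marked vertex, and repeating this indefinitely. If $\T$ is a subgraph of $\G$ and
$\sum_{y\text{ marked}}\tau_\K(a,y)>1$, then $\theta(W)>0$.
\end{lemma}
\begin{proof}
Let $\T_l$ consist of the first $l$ generations of copies. The density \eqref{eq:mu} on $\T_l$
factorizes, so the increments of $u$ in different copies are independent and have
the law $\mu_a^W$ of $\K$. In $\K$, the measure
$\sum_y\E[e^{u_y/2};u_y\in\cdot\,]$ has total mass $\mathfrak m>1$. By (P3), it is symmetric and
non-degenerate, and it has finite variance. Let $S_l$ be a random walk whose step law is this measure
divided by $\mathfrak m$. The expected number of marked vertices of generation $l$ with $e^{u}\ge2$ is
\[
\mathfrak m^l\,\E\big[e^{-S_l/2};S_l\ge\log2\big]
\ge\mathfrak m^le^{-\sqrt l}\,\Pp(\sqrt l\le S_l\le2\sqrt l\,).
\]
It exceeds $1$ for large $l$, by the central limit theorem. We take such a $\T_l$ as a new $\K$.

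Let $\cR_y$ be the effective resistance between $a$ and $y$ in $\K$ for the
conductances $We^{u_i+u_j}$. For large $\cR$, the expected number of marked $y$
with $e^{u_y}\ge2$ and $\cR_y\le\cR$ still exceeds $1$. The corresponding
Galton--Watson process survives with some probability $p_0>0$. On survival, each
generation contains a vertex whose resistance to $a$ is at most
$\cR\sum_{i\ge0}4^{-i}\le2\cR$.

Given $R$, take $l$ so large that the marked vertices of generation $l$ lie in
$A=\T_l\setminus B(a,R)$, and put $S=\T_l\setminus(A\cup\{a\})$. The effective
conductance from $a$ to $A$ equals $\sum_{y\in A}w^S(a,y)\psi^a_y$. It is at least
$1/(2\cR)$ with probability at least $p_0$. By (P3), its conditional mean given
$\beta_S$ is $w=\sum_{y\in A}w^S(a,y)$. Markov's inequality yields
$\Pp(w\ge p_0/(4\cR))\ge p_0/2$. Hence
$F_R\ge\tau_{\T_l}(a,A)=\E\Phi(w)$ is bounded below uniformly in $R$.
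\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:apriori}]
We may assume that $n$ is large. For each $b$ with $d(o,b)=n$, fix a finite connected
set $D_b$ in which $a=o$ and $b$ are exposed, if there is one. It suffices to bound
$\sum_b\tau_{D_b}(a,b)$ uniformly in this choice. By continuity, we may assume $W<W_c$.

Fix $o'$ with $d(o,o')>4C_0+2d_0$ and let $\sH=\{y:d(y,o')<d(y,o)\}$. A geodesic
from $o$ to $o'$ enters $\sH$ through an edge $(o_-,o_+)$. Geodesics from points of
$\sH$ to $o'$ stay in $\sH$, and geodesics from points of $\sH^c$ to $o$ stay in $\sH^c$. A
\emph{bridge} is a pair $(g,D)$, where $g\in\Gamma$ is such that $g\sH$ and $\sH^c$
are disjoint and non-adjacent, and $D\subset\sH\setminus g\sH$ is a finite connected set
containing $o_+$ and $go_-$. Its \emph{value} is $\tau_D(o_+,go_-)\Phi(W)$.

\smallskip\noindent\emph{Step 1: from exposed pairs to bridges.}
Let $q$ witness that $b$ is exposed in $D_b$. By (G3), there is $\gamma$ with
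$d(q,\gamma o)\le C_0$ and $(b|\gamma o')_q\le C_0$. Let $y\in\gamma\sH$. Then
$(y|\gamma o')_{\gamma o}>2C_0+d_0$, while $(b|\gamma o')_{\gamma o}\le2C_0$. So
\eqref{eq:hyp} gives $(b|y)_{\gamma o}\le2C_0+d_0$, and hence
$(y|q)_b\ge L-3C_0-d_0>M+d_0$. Since $a\in D_b$, it follows that
\begin{align}\label{eq:shadow}
y\notin D_b\quad\text{and}\quad(y|a)_b\le M+d_0\qquad\text{for all }y\in\gamma\sH.
\end{align}
Exchanging the roles of $o$ and $o'$, we find in the same way $\gamma'$ with
$d(a,\gamma'o')\le C$, such that all $y\in\gamma'\sH^c$ satisfy $y\notin D_b$ and
$(y|b)_a\le M+d_0$. As $(y|a)_b+(y|b)_a=n$, the sets $\gamma\sH\cup\{b\}$ and
$\gamma'\sH^c\cup\{a\}$ are at distance at least $n-C$. Add to $D_b$ paths of bounded length from
$a$ to $\gamma'o_+$ within $\gamma'\sH$, and from $b$ to $\gamma o_-$ within $\gamma\sH^c$,
and apply $\gamma'^{-1}$. This gives a bridge with $g_b=\gamma'^{-1}\gamma$. By
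Lemma \ref{le:basic}(c,e), its value is at least $c\,\tau_{D_b}(a,b)$.

The elements $\gamma'$ belong to a fixed finite set. If $y\in g_b\sH$, then by
\eqref{eq:shadow} and (G1), the vertex $\gamma'^{-1}b$ is within bounded distance of the
point at distance $n$ from $o$ on a geodesic from $o$ to $y$ (or of $y$, if this geodesic is
shorter). So each $g_b\sH$ meets at most $C$ of the others. We can therefore select a family
$\mathcal B$ of these bridges whose sets $g\sH$ are disjoint, and whose total value
$\mathfrak m$ is at least $c\sum_b\tau_{D_b}(a,b)$. It remains to show that $\mathfrak m\le1$.

\smallskip\noindent\emph{Step 2: from bridges to a tree.}
Suppose that $\mathfrak m>1$. We identify a word $\omega$ over $\mathcal B$ with the product of its group
elements. The sets $\omega\sH$ are nested for a word and its prefixes, and disjoint
for incomparable words. To a word $\pi$ followed by a letter $(g,D)$ we associate the
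\emph{piece} made of the subgraph induced by $\pi D$ and the edge $\pi g(o_-,o_+)$. It lies in $\pi\sH$ and
meets $\pi g\sH$ only in $\pi go_+$. Let $j$ be an integer larger than the diameter of every piece.
The pieces of a word $\omega$ form a chain with cut vertices. By Lemma
\ref{le:basic}(b), the two-point function between its ends $o_+$ and $\omega o_+$ is
the product of the values of the letters.

Fix a letter $s$, of value $t>0$, and choose $k$ with $\mathfrak m^kt^j>1$. Let $\K$ be
the union of the chains of the words $\omega s^j$, $\omega\in\mathcal B^k$, with root $o_+$
and marked vertices $y_\omega=\omega s^jo_+$. By Lemma \ref{le:basic}(c),
$\sum_\omega\tau_\K(o_+,y_\omega)\ge\mathfrak m^kt^j>1$.

We claim that $\K$ meets $\omega s^j\sH$ only in $y_\omega$. Consider a piece $(\pi,g)$ of $\K$.
If $\pi g$ is a prefix of $\omega s^j$, or if $\pi$ is not, the claim for this piece
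follows from nestedness or disjointness. In the remaining case, $\pi$ is a proper
prefix of $\omega$, so $\pi o_+\notin\omega\sH$. The distance from $\omega\sH^c$ to
$\omega s^j\sH$ exceeds $j$, so the piece misses $\omega s^j\sH$. This proves the claim.
Since $\K\subset\sH$, the translates $\omega s^j\K$ and their iterates form a subgraph $\T$ as in
Lemma \ref{le:branching}. Hence $\theta(W)>0$, contradicting $W<W_c$.
\end{proof}

\section{Barriers}\label{se:barriers}

From now on $\Lambda=\Lambda_R$, and $R$ is large. Let $\bar\tau(a,b)$ be the maximum of
$\tau_\Lambda(\gamma a,\gamma b)$ over $\gamma\in\Gamma$. Let $\tau^*_\Lambda(a,b)$ be the maximum of
$\tau_D(\gamma a,\gamma b)$ over $\gamma\in\Gamma$ and the sets $D\subset\Lambda$ in which $\gamma a$ and
$\gamma b$ are exposed. Empty maxima are zero. Both kernels are symmetric and $\Gamma$-invariant, and
$\tau^*_\Lambda\le\min(\bar\tau,\tau^*)$. Put
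\begin{align}
X=\sum_b\bar\tau(o,b),\qquad Y=\sum_b\tau^*_\Lambda(o,b)\,e^{-\kappa d(o,b)/4}\le X .
\end{align}
By Proposition \ref{pr:apriori}, $Y\le C$ at $W_c$. The choice of the barriers in the next
proof follows the idea of \cite[Lemma 2.6]{Gou14}. We arrange in addition that their points are exposed.

\begin{lemma}[Avoiding a ball]\label{le:barrier}
Let $x$ be a vertex, $r\ge C\log(2+Y)$, and $A,A'\subset D\subset\Lambda\setminus B(x,r)$. If
$(z|z')_x\le M_0$ for all $z\in A$ and $z'\in A'$, then
$\tau_D(A,A')\le\exp(-e^{cr})$.
\end{lemma}
\begin{proof}
Write $|z|=d(x,z)$ and
\[
s(z)=\rho_x(z,A),\qquad s^\pm(z)=s(z)\pm C_2e^{-\kappa|z|},\qquad C_2=2e^{\kappa(C_0+d_0)} .
\]
Then $s=0$ on $A$ and $s\ge c_1:=e^{-\kappa M_0}/2$ on $A'$. Along an edge at $z$, the functions $s$ and
$s^\pm$ change by at most $Ce^{-\kappa|z|}$. Let $\alpha=e^{-c_2r}$, with $c_2\le\kappa/2$ chosen below,
and $N=\lfloor c_1/(5\alpha)\rfloor$. On $D$, these changes and the differences $|s^\pm-s|$ are at most $\alpha/10$.
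For $1\le i\le N$, take levels $t_i\in[(5i-4)\alpha,(5i-3)\alpha]$ and $t_i'\in[(5i-2)\alpha,(5i-1)\alpha]$, and put
\[
P_i=\{s^+\le t_i\},\qquad Q_i=\{s^-\ge t_i'\},\qquad S_i=D\setminus(P_i\cup Q_i).
\]
With $A_0=D\cap P_1\supset A$, $A_i=D\cap Q_i\cap P_{i+1}$, and $A_N=D\cap Q_N\supset A'$, the sets
$A_0,S_1,A_1,\dots,S_N,A_N$ partition $D$, and only consecutive ones are adjacent. Collapse each $A_i$
to a vertex. Lemma \ref{le:basic}(b,c,d) gives
\begin{align}\label{eq:product}
\tau_D(A,A')\le\prod_{i=1}^N\Sigma_i,\qquad
\Sigma_i=\sum_{z,z'}\tau_{S_i\cup\{z,z'\}}(z,z'),
\end{align}
where $z\in D\cap P_i$ and $z'\in D\cap Q_i$ are adjacent to $S_i$.

We check that $z$ and $z'$ are exposed in $S_i\cup\{z,z'\}$. Take $p$ as in \eqref{eq:extend}, and let
$(y|p)_z>M$. By \eqref{eq:hyp}, $(x|y)_z\le C_0+d_0$. Also $d(y,z)>M$. Therefore $|y|\ge|z|+1/\kappa$ and
$\rho_x(y,z)\le\frac12C_2e^{-\kappa|z|}$. This implies $s^+(y)\le s^+(z)$, so $y\in P_i$ and
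$y\notin S_i\cup\{z,z'\}$. The argument for $z'$ is the same, with $s^-$.

Now choose $t_i$ and $t_i'$ independently and uniformly. A given pair $(z,z')$ occurs in $\Sigma_i$ with
probability at most
\[
C\alpha^{-2}e^{-\kappa(|z|+|z'|)}\le C\alpha^{-2}e^{-\kappa r}e^{-\kappa d(z,z')/2}.
\]
It can occur only if $\rho_x(z,z')\ge\alpha$, which forces $(z|z')_x\le\kappa^{-1}\log(1/\alpha)$. The
resulting upper bound for the mean of $\Sigma_i$ is a sum over $(z,z')$ of a $\Gamma$-invariant function of
$(x,z,z')$. All stabilizers have the same finite order, so we may instead fix $z=o$ and sum over $(x,z')$.
For given $z'$, there are at most $C(d(o,z')+1)\alpha^{-C}$ admissible $x$, by (G1). Thus the mean of
$\Sigma_i$ is at most $C\alpha^{-C}e^{-\kappa r}Y$. For small $c_2$ and $r\ge C\log(2+Y)$, this is at most $1/e$.
Since $\Sigma_i$ depends only on $(t_i,t_i')$, we can choose the levels so that all $\Sigma_i\le1/e$.
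Then \eqref{eq:product} is at most $e^{-N}$.
\end{proof}

\paragraph{A good event.}
Suppose that $Y\le R^C$, and let $\beta$ be the potential on the graph $\Lambda$. Let $r=\lceil C\log R\rceil$,
with a constant so large that Lemma \ref{le:barrier} gives the bound $e^{-R^3}$ below.
For $x\in\Lambda$ and $v\in\Lambda\setminus B_x$, define
\[
B_x=\{z\in\Lambda:d_\Lambda(x,z)\le r\},\qquad
U_x(v)=\{z\in\Lambda\setminus B_x:(z|v)_x>M_0\}\ni v .
\]
Let $\A$ be the event that $\beta_z\le R^3$ for all $z\in\Lambda$, and that for all such $x$ and $v$
\begin{align}\label{eq:good}
\varphi^{U_x(v)}\big(v,\ \Lambda\setminus(B_x\cup U_x(v))\big)\le e^{-R^2}.
\end{align}
By (G2), $B_x\supset\Lambda\cap B(x,r-C)$. So Lemmas \ref{le:basic}(d) and \ref{le:barrier} show that the half
moment of the left side of \eqref{eq:good} is at most $e^{-R^3}$. Together with \eqref{eq:expmoment} and
$|\Lambda|\le e^{CR}$, this gives $\Pp(\A^c)\le e^{-R^2}$. On $\A$, \eqref{eq:harnack} yields, for all $x,z,z'\in\Lambda$,
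\begin{align}\label{eq:lipschitz}
|\log\psi^x_z-\log\psi^x_{z'}|\le4\,d_\Lambda(z,z')\log R .
\end{align}
In particular, $e^{-CR\log R}\le\psi^x_z\le e^{CR\log R}$ on $\A$.

We call a quantity \emph{negligible} if it is at most $e^{-R^{3/2}}$. By \eqref{eq:harnack} and
\eqref{eq:expmoment}, each fixed moment of $\psi^x_z$ is at most $e^{CR}$. So the contribution of $\A^c$ to the
expectation of a bounded number of factors $\sqrt{\psi^x_z}$ is negligible.

Finally, let $Z_x$ be the maximum of $\prod_v(1+2\beta_v/W)$ over the self-avoiding paths in $\Lambda$ which start
at $x$ and have length at most $r-1$. It is independent of $\beta_{\Lambda\setminus B_x}$. By
\eqref{eq:expmoment} and \eqref{eq:harnack},
\begin{align}\label{eq:Z}
\E Z_x^2\le R^C,\qquad\psi^x_z\le Z_x\ \text{ for }z\in B_x,\qquad
\psi^x_z\ge\frac1{R^8Z_x}\ \text{ on $\A$, if }d_\Lambda(x,z)\le r+1 .
\end{align}

\section{The critical window}\label{se:window}

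\begin{proposition}[Susceptibility]\label{pr:window}
There is $A<\infty$ such that $X\le R^A$ and $Y\le C$ for all large $R$ and all $W\le W_c+R^{-A}$.
\end{proposition}
\begin{proof}
\emph{Step 1: $X\le R^C$ at $W_c$.}
Let $a,b\in\Lambda$ with $d(a,b)\ge4r$, and put $S=\Lambda\setminus(B_a\cup B_b)$. Split a walk from $a$ to $b$ at its
first visit $z'$ to $B_b$, and at its last earlier visit $z$ to $B_a$. The two outer parts contribute at most
$\psi^a_z$ and $\psi^b_{z'}$. So
\[
w^{\Lambda\setminus\{a,b\}}(a,b)\le Z_aZ_b\sum_{z\in B_a,\,z'\in B_b}w^S(z,z').
\]
Let $D=D(z,z')=U_a(z')\cap U_b(z)\subset S$. Read a walk counted in $w^S(z,z')$ backwards from $z'$. If one of its inner
vertices is outside $U_a(z')$, we split it at the first such vertex $y$. By \eqref{eq:good}, these walks have
total weight at most $2\beta_{z'}e^{-R^2}\max_y\psi^z_y$ on $\A$. The same applies to $U_b(z)$. Hence
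$w^S(z,z')\le w^D(z,z')+e^{-R^2/2}$ on $\A$. The variables $Z_a$, $Z_b$, and $w^D(z,z')$ are independent. By the
properties of $\Phi$, \eqref{eq:Z}, and Lemma \ref{le:basic}(a,d),
\[
\tau_\Lambda(a,b)\le R^C\sum_{z,z'}\tau_{D\cup\{z,z'\}}(z,z')+\text{negligible}.
\]
Only pairs $z,z'$ adjacent to $D$ contribute. Let $D'$ be the union of $D$ with geodesics $[a,z]$ and $[z',b]$. By
Lemma \ref{le:basic}(c,e), the summand is at most $C^r\tau_{D'}(a,b)$.

The vertex $a$ is exposed in $D'$. Indeed, by \eqref{eq:extend} take $p$ with $(z'|p)_a\le C_0$. Every
$y\in D\cup[z',b]$ has $(y|z')_a>M_0$, so $(y|p)_a\le C_0+d_0$ by \eqref{eq:hyp}. For $y\in[a,z]$ we have
$(y|p)_a\le(z|p)_a\le C_0+d_0+1\le M$. Likewise $b$ is exposed. We conclude that
$\bar\tau(a,b)\le R^C\tau^*(a,b)+\text{negligible}$ if $d(a,b)\ge4r$. Since $|B(o,4r)|\le R^C$ and $\bar\tau$ vanishes
beyond distance $2R$, Proposition \ref{pr:apriori} gives $X\le R^{A_0}$ at $W_c$, for some $A_0$.

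\smallskip\noindent\emph{Step 2: $dX/dW\le R^C$ as long as $X\le2R^{A_0}$.}
Under this assumption $Y\le2R^{A_0}$, so the good event is available. Let $a,b\in\Lambda$, let $e=\{i,j\}$ be an edge of
$\Lambda$, and let $x$ be a center of $a,b,j$. Write $\psi=\psi^x$. By \eqref{eq:hyp} and the choice of $M_0$, the sets
$U_x(v)$, for $v\in\{a,b,j\}\setminus B_x$, are disjoint and non-adjacent. We claim that on $\A$
\begin{align}\label{eq:Delta}
|\Delta_e|\le R^CZ_x\psi_j+e^{-R^2/2}.
\end{align}
If $d_\Lambda(x,j)\le r+1$, this follows from $|\Delta_e|\le1$ and \eqref{eq:Z}. Otherwise, note that the Dirichlet
energy of $f_e$ is at most that of the indicator of $j$, which is at most $2\beta_j\psi_j^2$. By \eqref{eq:Z}, the
resistance between $x$ and any $z\in B_x$ is at most $R^CZ_x^2$. Therefore $|f_e(z)-f_e(x)|\le R^CZ_x\psi_j$ on $B_x$.
For $v\in\{a,b\}\setminus B_x$, the function $f_e$ is harmonic on $U_x(v)$. The Markov chain started at $v$ leaves
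this set into $B_x$, except with probability at most $e^{-R^2}\max_z\psi_z/\psi_v$, by \eqref{eq:good}. This proves
\eqref{eq:Delta}.

For $v\in\{a,b,j\}$, put $L_v=1$ if $v\in B_x$ and $L_v=\varphi^{U_x(v)}(v,B_x)$ otherwise. By \eqref{eq:good} and
\eqref{eq:Z}, we have $\psi_v\le Z_xL_v+e^{-R^2/2}$ on $\A$. The variables $Z_x,L_a,L_b,L_j$ are independent by (P1), and Lemma
\ref{le:basic}(c,d) gives
\[
\E\sqrt{L_v}\le\sigma(x,v):=\sum_{z\in B(x,r)}\bar\tau(z,v).
\]
Using $\Delta_e^2\le|\Delta_e|^{1/2}$ and \eqref{eq:Delta} in Lemma \ref{le:derivative}, we obtain
\begin{align*}
\frac{\partial\tau_\Lambda(a,b)}{\partial W_e}
&\le R^C\,\E\Big[Z_x^2\sqrt{L_aL_bL_j}\Big]+\text{negligible}\\
&\le R^C\sigma(x,a)\sigma(x,b)\sigma(x,j)+\text{negligible}.
\end{align*}
The kernel $\sigma$ is $\Gamma$-invariant, and its row and column sums equal $|B(o,r)|X\le R^C$. Summing over $e$, we find
\[
\frac{d\tau_\Lambda(a,b)}{dW}\le R^C\sum_x\sigma(x,a)\sigma(x,b)+\text{negligible}.
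\]
The right side is $\Gamma$-invariant, so it also bounds the derivative of the Lipschitz function
$W\mapsto\bar\tau(a,b)$ almost everywhere. Summation over $b\in B(o,2R)$, with $a=o$, completes this step. Consequently,
$X\le2R^{A_0}$ for $W\le W_c+R^{-A}$, if $A$ is large enough.

\smallskip\noindent\emph{Step 3: $Y\le C$.}
Choose $A_1$ so that the vertices $b$ with $d(o,b)>A_1\log R$ contribute at most $2R^{A_0-\kappa A_1/4}\le1$ to $Y$. There
are at most $R^C$ other vertices $b$. By the second bound of Lemma \ref{le:derivative}, $d\tau_D/dW\le CX$ for every
$D\subset\Lambda$. So for each of these vertices, $\tau^*_\Lambda(o,b)$ exceeds its value at $W_c$ by at most
$CR^{A_0-A}$. After enlarging $A$, the claim follows from Proposition \ref{pr:apriori}.
\end{proof}

\section{Confinement}\label{se:confinement}

Let $W\le W_c+R^{-A}$ and $\xi=R^{1/3}$. Fix $y$ with $d(o,y)=R$ and a geodesic $o=x_0,\dots,x_R=y$. Write
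$u=\log\psi^o$ for the field on $\Lambda$, and consider the event
\[
\cC_y=\big\{|u_{x_j}|\le6\xi\text{ for all }j\big\}\cap
\big\{|u_z-u_{z'}|\le4\log R\text{ for all }z\sim z'\text{ in }\Lambda\big\}.
\]

\begin{proposition}[Cost of confinement]\label{pr:confinement}
For large $R$,
\begin{align}
\E\big[e^{u_y/2};\cC_y\big]\le\exp\big(-R^{1/3}(\log R)^{-C}\big)\,\tau_\Lambda(o,y)+e^{-cR\log^2R}.
\end{align}
\end{proposition}
\begin{proof}
We condition on the potential outside a thin tube around the geodesic, show that the weights induced on the tube
have short range at many places, and deform the field at these places.

\smallskip\noindent\emph{Step 1: walks avoiding many balls.}
Let $r_1=\lceil C\log\log R\rceil$. As $Y\le C$, the constant can be chosen such that Lemma \ref{le:barrier} gives the bound
$e^{-\log^2R}$ at radius $r_1$. Put $M_1=2d_0+1$ and $l_0=\lceil2M_1\rceil+1$. Let $J$ be a set of multiples of
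$l_0$ in $[2r_1,R-2r_1]$, and $\Lambda_J=\Lambda\setminus\bigcup_{j\in J}B(x_j,r_1)$. Then
\begin{align}\label{eq:holes}
\tau_{\Lambda_J}(o,y)\le\exp(-|J|\log^2R).
\end{align}
To see this, consider the $1$-Lipschitz function $q(z)=(z|y)_o$. If $q(z)\le j-M_1$ and $q(z')\ge j+M_1$, then
$(z|o)_{x_j}\ge M_1$ and $(z'|y)_{x_j}\ge M_1$. Since $(o|y)_{x_j}=0$, two applications of \eqref{eq:hyp} give
$(z|z')_{x_j}\le2d_0\le M_0$. The layers $\{|q-j|<M_1\}$, $j\in J$, divide the rest of $\Lambda_J$ into $|J|+1$
ranges of $q$. Collapse each range to a vertex. This gives a chain with cut vertices, and Lemma \ref{le:barrier}
applies to each of its $|J|$ links.

\smallskip\noindent\emph{Step 2: the induced weights.}
By (G2), there is $r_0=r_1+C$ such that the tube
\[
T=\{z\in\Lambda:\min_jd_\Lambda(z,x_j)\le r_0\}
\]
contains all the sets $\Lambda\cap B(x_j,r_1)$. We have $R\le|T|\le R(\log R)^C$. For $z\in T$, let $\pi(z)$ be an index
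attaining the minimum. For a pair $e=\{z,z'\}\subset T$, put $w_e=w^{\Lambda\setminus T}(z,z')$. The \emph{span} of $e$ is the
interval between $\pi(z)$ and $\pi(z')$; let $k_e$ be its length. With $k_0=100(r_0+l_0)$, we call $e$ \emph{short}
if $k_e<k_0$. The other pairs are \emph{heavy} if $w_e\ge R^{-17k_e}$, and \emph{light} otherwise. Edges of $\G$
are short. An interval $[j-1,j]\subset[0,R]$ is \emph{free} if it is not contained in the span of a heavy pair.

Let $\cE$ be the event that at least $R/2$ of these intervals are free and that $\sum_ew_e\le|T|\log^2R$. It depends
only on $\beta_{\Lambda\setminus T}$. We claim that
\begin{align}\label{eq:E}
\Pp(\cE^c)\le e^{-cR\log^2R}.
\end{align}
The Schur complement of $H_\beta$ on $T$ is positive definite. Testing it with a constant vector gives
$\sum_ew_e\le\sum_{z\in T}\beta_z$. So \eqref{eq:expmoment} takes care of the second condition.

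Suppose that $\A$ holds and that fewer than $R/2$ intervals are free. From a minimal cover of the others, we can choose heavy
pairs whose spans have disjoint interiors and total length at least $R/4$. Let $J$ consist of the multiples of $l_0$
lying in these spans at distance at least $3r_0$ from their ends. Then $|J|\ge R/(8l_0)$. Consider the walks from $y$
to $o$ which follow the geodesic outside the chosen spans, and cross the span of a chosen pair $\{z,z'\}$, $\pi(z)<\pi(z')$, as follows:
from $x_{\pi(z')}$ to $z'$ along a fixed shortest path, then to $z$ through $\Lambda\setminus T$, and then to $x_{\pi(z)}$
along a fixed shortest path. We stop them at their first visit to $o$. These walks stay in $\Lambda_J$ and make at
most $3R$ visits to $T$. Hence
\[
\varphi^{\Lambda_J\setminus\{o\}}(y,o)\ge R^{-CR}.
\]
For a given $J$, this inequality has probability at most $R^{CR}\exp(-|J|\log^2R)$, by Lemma \ref{le:basic}(d) and
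\eqref{eq:holes}. There are at most $2^R$ sets $J$, so \eqref{eq:E} follows. Since $\E e^{u_y}=1$, the
Cauchy--Schwarz inequality gives $\E[e^{u_y/2};\cE^c]\le e^{-cR\log^2R}$.

\smallskip\noindent\emph{Step 3: deformation.}
Fix $\beta_{\Lambda\setminus T}$ in $\cE$. By (P3), the restriction of $u$ to $T$ has the density $p_w$ of
\eqref{eq:mu} with the weights $w$. Let $\cC\subset\R^T$ be the set defined like $\cC_y$, with $T$ in place of $\Lambda$.
For a constant $A_2$ chosen below, put
\[
l=\lceil\xi^2(\log R)^{A_2}\rceil,\qquad n=\lfloor R/(4l)\rfloor,\qquad b=7\xi k_0/l .
\]
Divide the first $2ln$ free intervals into $n$ consecutive groups of $2l$. For $\sigma\in\{\pm1\}^n$, define $f_\sigma$ on
$[0,R]$ by $f_\sigma(0)=0$ and by its slopes. The slope is $7\xi\sigma_i/l$ on the first $l$ intervals of the $i$-th group,
$-7\xi\sigma_i/l$ on the last $l$, and zero on all other intervals. Extend it to $T$ by $f_\sigma(z)=f_\sigma(\pi(z))$.
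Then $f_\sigma(o)=f_\sigma(y)=0$. Two of these functions differ by $14\xi$ at some $x_j$, so the sets $\cC+f_\sigma$ are disjoint.

Put $w'_e=w_e/\cosh b$ for short pairs, $w'_e=w_e$ for heavy pairs, and $w'_e=0$ for light pairs. Let $f=f_\sigma$, and write
$\nabla_e$ for the increment along $e$. Then $w'_e\cosh\nabla_ef\le w_e$ for all $e$. The Cauchy--Schwarz inequality gives
$D_{w'}(u+f)D_{w'}(u-f)\ge D_{w'}(u)^2$. With $\cosh(s+t)+\cosh(s-t)=2\cosh s\cosh t$, it follows that
\begin{align}\label{eq:MW}
p_w(u)\le e^{\sum_e(w_e-w'_e)}\sqrt{\frac{D_w(u)}{D_{w'}(u)}}\,\sqrt{p_{w'}(u+f)\,p_{w'}(u-f)} .
\end{align}
On $\cE$, we have $\sum_e(w_e-w'_e)\le b^2|T|\log^2R+1$. To bound the ratio of the tree sums for $u\in\cC$, first
restore the weights of the short pairs. This multiplies $D_{w'}$ by at most $(\cosh b)^{|T|}$. Then add the light pairs one
at a time. Adding $e=\{z,z'\}$ multiplies the tree sum by $1+w_ee^{u_z+u_{z'}}\cR_e$, where $\cR_e$ is the current
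effective resistance between $z$ and $z'$. These two points are joined in $T$ by a path of at most $2k_e$ edges of $\G$.
The gradient bound in $\cC$ gives $e^{u_z+u_{z'}}\cR_e\le2k_eR^{16k_e}/W$. So each factor is at most $1+R^{-4}$, and their
product is at most $2$.

Thus, on $\cC$, the prefactor in \eqref{eq:MW} is at most $C\exp(b^2R(\log R)^C)$. If $A_2$ is large enough, this is at most
$Ce^{n/4}$. We bound the geometric mean in \eqref{eq:MW} by the arithmetic mean, and average over $\sigma$. As $f_{-\sigma}=-f_\sigma$,
\begin{align*}
\int_\cC e^{u_y/2}p_w(u)\,du
&\le Ce^{n/4}2^{-n}\sum_\sigma\int_{\cC+f_\sigma}e^{u_y/2}p_{w'}(u)\,du\\
&\le Ce^{-n/4}\int e^{u_y/2}p_{w'}(u)\,du
\le Ce^{-n/4}\int e^{u_y/2}p_w(u)\,du .
\end{align*}
The last step is Lemma \ref{le:basic}(c). By (P3), the expectation of the last integral is $\tau_\Lambda(o,y)$. Since
$n\ge R^{1/3}(\log R)^{-C}$, the proposition follows.
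\end{proof}

\section{Proof of the main results}\label{se:proofs}

\begin{proof}[Proof of Theorem \ref{th:window} -- Critical window]
The first bound is contained in Proposition \ref{pr:window}. For the second one, put
\[
h=e^{-\xi},\qquad m=h^2/R^3,\qquad G_m=(H_\beta+m)^{-1},
\]
where $\beta$ is still the potential on $\Lambda$ with $\eta=0$. All entries of $G_m$ lie in $[0,1/m]$.

\smallskip\noindent\emph{Step 1: adding a mass.}
In the wired ball, let $\eta_x$ be the weight between $x$ and $\delta_R$. It is bounded, and zero unless $d(o,x)=R$.
Increase all $\eta_x$ by $h$. By Lemma \ref{le:basic}(c), this does not decrease $F_R$. By (P1) and (P2), the variable
$e^{u_o}$ in the new model has the law of $\sum_xH_{\beta+\zeta}^{-1}(o,x)(\eta_x+h)$, where the $\zeta_x$ are independent of
$\beta$ and satisfy $\E e^{-\lambda\zeta_x}\le e^{h(1-\sqrt{1+\lambda})}$ for $\lambda\ge0$. Markov's inequality with $\lambda=h^2/m^2$ gives
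$\Pp(2\zeta_x\le m)\le Ce^{-R^3/2}$. Since $e^{u_o}$ has mean $1$, the Cauchy--Schwarz inequality yields
\begin{align}\label{eq:mass}
F_R\le\E\Big(\sum_{x\in\Lambda}G_m(o,x)(\eta_x+h)\Big)^{1/2}+\text{negligible}.
\end{align}
The walk expansion shows that
\begin{align}\label{eq:Gm}
G_m(o,x)\le\min\{G(o,o),1/m\}\,\psi^o_x .
\end{align}
By (P2), the two factors are independent, and the half moment of the first one is at most $C\log(1/m)\le C\xi$. Hence
$\sum_x\E\sqrt{G_m(o,x)}\le C\xi X$.

We split the sum in \eqref{eq:mass} into three parts and use the subadditivity of the square root. The terms with the
factor $h$ contribute at most $C\sqrt h\,\xi X$. Among the terms with the factor $\eta_y$, those with $G_m(o,y)<h$ satisfy
$G_m(o,y)\le\sqrt{hG_m(o,y)}$. By Jensen's inequality, they contribute at most $C(\sqrt h\,\xi X)^{1/2}$. Therefore
\begin{align}\label{eq:three}
F_R\le R^Ch^{1/4}+C\sum_{y:\,d(o,y)=R}\E\big[\sqrt{G_m(o,y)};\ G_m(o,y)\ge h\big].
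\end{align}

\smallskip\noindent\emph{Step 2: the remaining fields are confined.}
We show that $\A\cap\{G_m(o,y)\ge h\}\subset\cC_y$. The gradient bound is \eqref{eq:lipschitz}. Let $x$ be a point of the
geodesic. If $o$ or $y$ lies in $B_x$, all walks from $y$ to $o$ visit $B_x$. Otherwise $o\notin U_x(y)$, because $(o|y)_x=0$. Then,
by \eqref{eq:good}, the walks avoiding $B_x$ contribute at most $e^{-R^2}/m\le h/2$ to $G_m(o,y)$. In both cases, splitting the other walks at their
first visit to $B_x$ gives
\[
\frac h2\le\sum_{z\in B_x}\frac{G_m(o,z)G_m(z,y)}{G_m(z,z)}
\le\frac{2R^3+m}m\sum_{z\in B_x}G_m(o,z).
\]
So $G_m(o,z)\ge hmR^{-C}$ for some $z\in B_x$. The walk expansion gives $\psi^o_z\ge G_m(o,z)/G_m(o,o)\ge mG_m(o,z)$, and
in the same way $\psi^z_o\ge mG_m(o,z)$. On the other hand, $\psi^o_z\psi^z_o\le1$, since $G$ is positive definite. Thus
$|u_z|\le5\xi+C\log R$. By \eqref{eq:lipschitz}, $|u_x|\le5\xi+C\log^2R\le6\xi$, as claimed.

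The contribution of $\A^c$ to \eqref{eq:three} is negligible, because $G_m\le1/m$. The event $\cC_y$ is determined by
$\psi^o$, so it is independent of $G(o,o)$. By \eqref{eq:Gm} and Proposition \ref{pr:confinement},
\[
F_R\le R^Ch^{1/4}+C\xi X\exp\big(-R^{1/3}(\log R)^{-C}\big)+C\xi|\Lambda|e^{-cR\log^2R}.
\]
Since $X\le R^A$ and $|\Lambda|\le e^{CR}$, the theorem follows after enlarging $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} -- Essential singularity]
We have $\theta\le F_R$ for all $R$. Letting $R\to\infty$ in Theorem \ref{th:window} gives $\theta(W_c)=0$. For
$W=W_c+\eps$, apply the same theorem with $R=\lfloor\eps^{-1/A}\rfloor$. The positivity of $\theta(W_c+\eps)$ holds by the
definition of $W_c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:walk} -- Escape probability and local time]
Take again $R=\lfloor\eps^{-1/A}\rfloor$. Until it leaves $\Lambda_R$, the VRJP on $\G$ agrees with the VRJP on the wired
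ball. On the latter graph, write $\delta=\delta_R$, $\psi=\psi^o$, and $w=w^{\Lambda_R\setminus\{o\}}(o,\delta)$. By
\cite{ST15}, the jump chain is a mixture of the Markov chains with conductances $W_{ij}\psi_i\psi_j$. So it reaches $\delta$
before returning to $o$ with probability $\E P$, where $P=w\psi_\delta/\sum_{j\sim o}W\psi_j\le1$. For a neighbor $j$ of $o$,
\[
\E P\le\E P^{1/4}\le C\big(\E\sqrt{w\psi_\delta}\big)^{1/2}\big(\E\psi_j^{-1/2}\big)^{1/2}.
\]
By (P3), the last factor is bounded, and
$\E\sqrt{w\psi_\delta}=\E[\sqrt w\,\Phi(w)]\le(\E w)^{1/2}F_R^{1/2}$. Moreover, $\E w\le\sum_{j\sim o}W\,\E\psi^\delta_j\le C$.
Hence the escape probability is at most $CF_R^{1/4}$.

By the isomorphism theorem of \cite{BHS19}, the expected time spent at $o$ before leaving $\Lambda_R$ equals
$\E\hat G^{(R)}(o,o)$, where $\hat G^{(R)}$ is the Green's function of the wired ball in \cite{SZ19,DMR17}. The second martingale
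$(\psi^{(R)})^2-\hat G^{(R)}(o,o)$ of these papers has mean $1$. By H\"older's inequality,
$1=\E\psi^{(R)}\le F_R^{2/3}\,(\E(\psi^{(R)})^2)^{1/3}$. So the expected time is at least $F_R^{-2}-1$. Both claims now follow from
Theorem \ref{th:window}.
\end{proof}

\end{document}
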